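\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\trel}{t_{\rm rel}}
\newcommand{\tent}{t_{\rm ent}}
\newcommand{\tPi}{\tilde\Pi}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}

\begin{document}
\title{The dynamical critical exponent of the Ising and $O(N)$ models in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small
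\noindent{\bf Abstract.} The dynamical critical exponent of the nearest-neighbour Ising and $O(N)$ models on $\Z^d$ is shown to be $z=2$ for all sufficiently large $d$. The relaxation time of the heat-bath (Glauber) dynamics and the constant in the tensorization of entropy are of order $(\beta_c-\beta)^{-1}$ as $\beta\nearrow\beta_c$. At $\beta_c$ they are of order $\ell^2$ in a cube of side $\ell$ with free boundary. The upper bounds hold for all boundary conditions and external fields. The proof switches on the interaction scale by scale, and expands each step in cumulant graphs around the non-Gaussian measure reached so far. After Wick ordering, every graph contains a loop that is small in high dimensions. No correlation inequality is used.

\medskip
\noindent{\bf Key words}: {\em Glauber dynamics, critical slowing down, spectral gap, logarithmic Sobolev inequality, generalized Feynman graphs, Wick ordering.}

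\medskip
\noindent{\bf MSC (2020)}: \underline{82C27}, 82C20, 82B20, 60K35

\tableofcontents
}

\section{Introduction}

Let $X$ be a Gaussian vector that relaxes to equilibrium by its Langevin equation. The eigenmodes of the covariance matrix evolve independently, and the slowest one needs a time equal to the largest eigenvalue. The second truncated moment decides the matter because all higher ones vanish. For a general measure only half of this survives. Linear observables still bound the relaxation time from below, but a nonlinear observable may be much slower.

In a ferromagnet the largest eigenvalue is the susceptibility $\chi$. The theory of critical slowing down predicts that above four dimensions no observable is much slower than the magnetization \cite{HH}. The relaxation time of a single spin dynamics should thus diverge like $\chi$, or equivalently like the square of the correlation length $\xi$. One says that the dynamical critical exponent is $z=2$.

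The difficulty lies in the upper bound. The classical theory of Glauber dynamics \cite{Ma} gives a positive spectral gap under mixing conditions, but not its critical behaviour. A polynomial bound at the critical point of the planar Ising model is due to Lubetzky and Sly \cite{LS}. The work closest to ours is that of Bauerschmidt and Dagallier \cite{BD}. Using the correlation inequality of Ding, Song and Sun \cite{DSS}, they bound the logarithmic Sobolev constant of the Ising model in $d\ge5$ by a power of $(\beta_c-\beta)^{-1}$, and at $\beta_c$ by a power of the side length. Their exponent grows with the non-universal amplitude of $\chi$, so it does not identify $z$. Sharp exponents are known on the complete graph \cite{DLP} and for hierarchical models \cite{BB2}. To our knowledge, $z$ has not been determined for the Ising model on $\Z^d$ for any $d\ge2$.

In this article we determine it in high dimensions, for any number $N$ of spin components. For $d\ge d_0(N)$ we prove that the relaxation time satisfies
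\[
\trel\asymp\chi\asymp\xi^2\asymp(\beta_c-\beta)^{-1}\qquad\text{on $\Z^d$, as }\beta\nearrow\beta_c ,
\]
and that in a cube of side $\ell$ with free boundary
\[
\trel\asymp\min\{(\beta_c-\beta)^{-1},\ell^2\}\qquad\text{for all }\beta\le\beta_c .
\]
The same holds for the tensorization constant of entropy. The precise statement is Theorem \ref{main}. The static estimates that we need are proved along the way. For $N=1$ the static exponents are classical \cite{Ai,Sa}; see also \cite{BHH,DMPS} for related models.

Our expansion resembles the calculus of Djah, Gottschalk and Ouerdiane \cite{DGO}, whose terminology we adopt. They expand around an arbitrary measure, with its truncated functions as ``empty'' vertices and the interaction as ``full'' vertices, and they remove self-contractions by Wick ordering relative to that measure. We expand continuously, with the Gibbs measure at one scale as the reference measure for the next. In high dimensions the full vertex at scale $T$ has matrix elements smaller than a high power of $1/T$. After Wick ordering it always sits in a loop, so crude polynomial bounds on the empty vertices suffice. The outcome is a bound on the covariance, valid in all external fields, that is precise enough not to lose any power of $\chi$.

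Several ideas are borrowed. Switching on the Fourier modes of a coupling gradually is standard in physics \cite{PR}, as are flow equations for spin systems \cite{KK} and the vertex renormalization of the linked cluster expansion \cite{Wo}. Tree bounds from a flow equation go back to \cite{BK}. The shift of the coupling by a multiple of the identity is used as in \cite{BB1}, and the continuity argument is of the kind known from the lace expansion \cite{Sl}. The passage from covariance bounds to entropy is that of Chen and Eldan \cite{CE}, see also \cite{BBD}.

The material is arranged as follows. Section \ref{s2} fixes the notation and lists the problems to be solved. Section \ref{s3} introduces the flow of couplings and bounds the empty vertices. In Section \ref{s4} we Wick order and estimate the loops. Section \ref{s5} contains the covariance bound. The thermodynamic limit is taken in Section \ref{s6}, and the dynamics is treated in Section \ref{s7}. Four elementary facts are proved in the appendices.

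\section{Heat-bath dynamics for the $O(N)$ model}\label{s2}

Fix $N\ge1$. The spins $\sigma_x\in\R^N$ satisfy $|\sigma_x|^2=N$, and $d\sigma$ is the product of the uniform probability measures on these spheres. The Ising model is the case $N=1$. Let $D(x,y)=1/2d$ for neighbours $x,y$ and $D(x,y)=0$ otherwise, and put $L=1-D$. Scalar kernels act on each spin component, and $|x-y|$ is the graph distance. For finite $V\subset\Z^d$ and $h\in(\R^N)^V$ let
\begin{equation}
d\mu_{V,h}\propto\exp\Big\{\frac\beta2\sum_{x,y\in V}D(x,y)\,\sigma_x\cdot\sigma_y+\sum_{x\in V}h_x\cdot\sigma_x\Big\}\,d\sigma .
\end{equation}
The free boundary condition is $h=0$, and any other boundary condition amounts to a choice of $h$. Gibbs measures on $\Z^d$ are always taken without external field. If there is only one, we call it $\mu_\beta$ and put
\[
\chi=\sum_x\mu_\beta(\sigma^1_0\sigma^1_x),\qquad \xi^2=\chi^{-1}\sum_x|x|_2^2\,\mu_\beta(\sigma^1_0\sigma^1_x).
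\]

In the heat-bath dynamics of a measure $\mu$, each spin is resampled at rate one from its conditional law. Write $\Var_x$ and $\Ent_x$ for variance and entropy under that law, where $\Ent_\mu\varphi=\mu(\varphi\log\varphi)-\mu(\varphi)\log\mu(\varphi)$. Let $\trel(\mu)$ and $\tent(\mu)$ be the best constants in
\begin{equation}
\Var_\mu\varphi\le\trel\sum_x\mu(\Var_x\varphi),\qquad
\Ent_\mu\varphi\le\tent\sum_x\mu(\Ent_x\varphi).
\end{equation}
Here $\varphi$ is bounded and depends on finitely many spins, and in the second inequality $\inf\varphi>0$. Then $\trel$ is the inverse spectral gap. Functions of one spin show that $\trel\ge1$, and functions close to a constant show that $\trel\le\tent$.

We solve the following problems for $d\ge d_0(N)$.
\begin{enumerate}
\item Find the first point $\beta_c$ at which $\chi$ diverges, and the behaviour of $\chi$ and $\xi$ as $\beta\nearrow\beta_c$.
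\item Find the order of $\trel(\mu_\beta)$ and $\tent(\mu_\beta)$ for $\beta<\beta_c$.
\item Find their order in finite cubes, up to and including $\beta_c$.
\end{enumerate}

Constants $C,c$ and those implicit in $O(\cdot)$ depend only on $N$ and on displayed indices, never on $d$. We increase $d_0$ finitely many times. The symbols $\|\cdot\|_2$ and $\|\cdot\|_\infty$ denote the operator norm on $\ell^2$ and the maximal row sum, and $\|k\|_1=\sum_x|k(x)|$ for a convolution kernel. Let $f(b)=\log\int e^{b\cdot\sigma_0}d\sigma_0$, and let $p_t=e^{-tL}$ be the heat kernel on $\Z^d$. We use four facts.
\begin{itemize}
\item[F1.] The function $f$ is even, its derivatives of every positive order are bounded, $f''\ge0$, and $c\min(1,|b|^2)\le1-f''(b)\le C\min(1,|b|^2)$.
\item[F2.] If $d\ge2M$, then $p_t(x)\le p_t(0)\le C_M(1+t)^{-M}$.
\item[F3.] For $\tau>0$ the probability kernel $q_\tau=e^{-\tau L}(1+\tau L)^{-1}$ satisfies $1-q_\tau=Lk$ with $\|k\|_1=2\tau$. Moreover $Dq_\tau\le(1+1/\tau)q_\tau$, and $q_\tau(y)\le e^{7d/\sqrt\tau}q_\tau(x)$ for neighbours $x,y$.
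\item[F4.] Let $X$ be a finitely supported convolution kernel on $\Z^d$, invariant under permutations and sign changes of the coordinates. Then $X=\sum_xX(x)+Lk$ with $\|k\|_1\le Cd\sum_x|X(x)||x|^4$.
\end{itemize}
By F1 the conditional covariance of a spin is at most one. Linear test functions therefore give
\begin{equation}\label{linear}
\trel(\mu_{V,h})\ge\|{\rm Cov}_{\mu_{V,h}}(\sigma)\|_2,\qquad \trel(\mu_\beta)\ge\chi ,
\end{equation}
where the second bound assumes summable correlations.

\section{Generalized Feynman graphs for a flow of couplings}\label{s3}

In this section we switch on the interaction gradually and bound the truncated functions along the way. Fix $R\ge2$ and $\beta\in[0,2]$. We work on a discrete torus $\Lambda$ of odd side length, large enough in terms of $d$ and $R$. A constant $\theta=\theta(N)\in(0,1]$ will be chosen in Lemma \ref{neumann}. For $1\le T\le R$ put
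\begin{equation}
u_T=\beta\,\frac{T^{-1}-R^{-1}}{1-R^{-1}},\qquad Q_T=\int_1^2e^{-\theta(T-1)rL}\,dr,\qquad J_T=\beta D-u_TDQ_T .
\end{equation}
Then $J_1=0$ and $J_R=\beta D$. With a dot for $\partial_T$, we have $u_T\le2/T$, $u_T\le T|\dot u_T|$ and $|\dot u_T|\le4T^{-2}$.

We need norms that behave well under the gluing of graphs and contain no factors of $d$.

\begin{Def}
Let $a_T=1/(1000T)$. Let $\cW_T$ be the cone of functions $\psi>0$ on $\Lambda$ with
\[
\begin{array}{ll}
D\psi\le e^{a_T}\psi&\text{if }T\le\sqrt d,\\
\psi(y)\le e^{a_T}\psi(x)\text{ for all neighbours }x,y\quad&\text{if }T>\sqrt d .
\end{array}
\]
For a kernel $X$ put $\|X\|_\psi=\max_x\psi(x)^{-1}\sum_y|X(x,y)|\psi(y)$. Now let $X(x_1,\dots,x_k)$, $k\ge2$, be a tensor whose entries are multilinear forms, and let $|\cdot|$ be the norm of such a form. The marginal $X^{ij}(x,y)$ is the sum of $|X|$ over all arguments with $x_i=x$ and $x_j=y$. We set
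\[
\|X\|_T=\sup_{\psi\in\cW_T}\max_{i\ne j}\|X^{ij}\|_\psi .
\]
\end{Def}

The cones shrink as $T$ grows, so $\|\cdot\|_T$ decreases in $T$. Every $\psi\in\cW_T$ has $D\psi\le e^{a_T}\psi$. The cone $\cW_T$ contains the constants and the functions $e^{\pm a_T\dist(\cdot,B)}$ for $B\subset\Lambda$. In particular
\begin{equation}\label{decay}
\sum_y|X(x,y)|\,e^{a_T|x-y|}\le\|X\|_T .
\end{equation}

There are two rules for evaluating graphs.
\begin{itemize}
\item {\em Trees.} If one leg of $X$ is contracted with one leg of $X'$, the result has norm at most $\|X\|_T\|X'\|_T$. Indeed, each of its marginals is bounded by a product of marginals of $X$ and $X'$, or by a marginal of one of them times a maximal row sum of the other.
\item {\em Loops.} Suppose two legs $x,y$ of $X$ are traced and summed against a scalar kernel $U(x,y)$, and at least two legs remain. The result has norm at most $N\max|U|\,\|X\|_T$. The same is true if $x$ is kept as an argument and only $y$ is summed.
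\end{itemize}

\begin{lem}\label{path}
For $1\le T\le R$ the following hold.
\begin{itemize}
\item[(i)] $\|J_T\|_T\le7$ and $\|\dot J_T\|_T\le CT^{-2}$.
\item[(ii)] $\max|\dot J_T|\le C_M\min(d^{-1},T^{-M})$ if $d\ge2M$.
\item[(iii)] $-CT^{-3}\le\dot J_T\le|\dot u_T|+CT^{-3}$ as quadratic forms.
\end{itemize}
\end{lem}
\begin{proof}
We have
\begin{equation}\label{Jdot}
\dot J_T=D\int_1^2\big(|\dot u_T|+u_T\theta rL\big)e^{-\theta(T-1)rL}\,dr .
\end{equation}
For $t\le2T$ we have $\|e^{-tL}\|_T\le\exp\{t(e^{a_T}-1)\}\le1.01$. This bounds $J_T$, and also $\dot J_T$ for $T\le2$. For $T\ge2$, integration by parts in $r$ gives
\[
(T-1)\dot Q_T=2e^{-2\theta(T-1)L}-e^{-\theta(T-1)L}-Q_T .
\]
Hence $\|\dot Q_T\|_T\le C/T$, and (i) follows.

For $\Lambda$ large and $t\le2R$, the entries of $De^{-tL}$ and $D^2e^{-tL}$ are at most $\min(1/2d,2p_t(0))$. So (ii) follows from (\ref{Jdot}) and F2.

For (iii) we pass to Fourier space. With $y=\theta r\hat L\in[0,4]$, the integrand in (\ref{Jdot}) is nonnegative and at most $|\dot u_T|(1+Ty)e^{-(T-1)y}\le|\dot u_T|(1+C/T)$. The factor $\hat D\le1$ is negative only where $\hat L>1$, and there the integrand is $O(e^{-\theta T})$.
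\end{proof}

We also allow dilution. For $s\in[0,1]^\Lambda$, regarded as a diagonal matrix, let $J^s_T=sJ_Ts$ and
\[
W_T(h)=\log\int\exp\{\tfrac12\sigma\cdot J^s_T\sigma+h\cdot\sigma\}\,d\sigma .
\]
Call the corresponding probability measure $\nu_{T,h}$. For $s=1_V$, the marginal of $\nu_{R,h}$ on $V$ is $\mu_{V,h}$, and the other spins are independent. The derivatives $W^{(k)}_T$ are the truncated functions of $\nu_{T,h}$, that is, the empty vertices. We write $m=W'$ and $G=W''$. A variation $\delta J$ of the coupling matrix is a full vertex with two legs. It gives the two first order graphs
\begin{equation}\label{firstorder}
\delta W=\tfrac12\,m\cdot\delta J\,m+\tfrac12\tr(\delta J\,G).
\end{equation}

Choose $\kappa_T=CT^{-3}$ such that $\dot J_T+\kappa_T\ge0$, and put $K_T=s(\dot J_T+\kappa_T)s$. Since $|\sigma_x|^2$ is constant, the function
\[
Z_T(h)=\int\exp\Big\{\tfrac12\sigma\cdot\Big(\int_1^TK_S\,dS\Big)\sigma+h\cdot\sigma\Big\}\,d\sigma
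\]
equals $e^{W_T(h)}$ up to a factor independent of $h$. It solves the heat equation $\partial_TZ=\frac12\tr(K_T\partial_h^2)Z$. For $S\le T$ let $\zeta$ be a centred Gaussian field with covariance $\int_S^TK$, and define
\[
\cP_{T,S}\,g(h)=\frac{\E[(Z_Sg)(h+\zeta)]}{Z_T(h)},\qquad \cL_S=\tfrac12\tr(K_S\partial_h^2)+m_S\cdot K_S\partial_h .
\]
Then $\cP_{T,S}$ is a probability kernel, $\cP_{T,T}=1$, and $\nu_{T,h}$ is the $\cP_{T,S}$-mixture of the measures $\nu_{S,\cdot}$. For smooth $g_S$ with bounded derivatives, the heat equation gives
\begin{equation}\label{duhamel}
\partial_S\,\cP_{T,S}\,g_S=\cP_{T,S}(\partial_S-\cL_S)g_S .
\end{equation}

We shall work under the following hypothesis, which is removed in Theorem \ref{cov}.
\begin{itemize}
\item[(H)] For all $T\in[1,R]$ and all $s,h$, the matrix $Y=1+J^s_TG_T$ is invertible. Moreover $\|G_T\|_T\le1000T$, and $\Pi_T=G_TY^{-1}$ satisfies $\|\Pi_T\|_T\le4$.
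\end{itemize}
A family of tensors $X_T(s,h)$ is called {\em tame} if $\|X_T\|_T\le CT^p$, with $C$ and $p$ independent of $d,R,\Lambda,\beta,s,h$. Finite sums of trees of tame tensors are tame.

\begin{lem}\label{trees}
Under (H), $W^{(k)}_T$ is tame for every $k\ge2$.
\end{lem}
\begin{proof}
The case $k=2$ is part of (H). Let $k\ge3$. Differentiating the equation for $\log Z_S$ gives
\[
(\partial_S-\cL_S)W^{(k)}_S=\sum_{\{I,I'\}}W_S^{(|I|+1)}K_S\,W_S^{(|I'|+1)} .
\]
The sum runs over the partitions of the $k$ legs into two nonempty sets. The $k$ partitions that contain a singleton give terms $G_SK_SW_S^{(k)}$. The others involve only the orders $3,\dots,k-1$.

Fix $T$, and let $n_k(S)=\sup_h\|W_S^{(k)}\|_T$ for $S\le T$. By F1, $n_k(1)\le C_k$. By (H) and Lemma \ref{path}, $\|G_S\|_T\|K_S\|_T\le C/S$. Averaging over $h$ does not increase a supremum of norms, so (\ref{duhamel}) yields
\[
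n_k(S)\le C_k+C_k\int_1^S\Big(\frac{n_k(S')}{S'}+\sum_{j=3}^{k-1}n_j(S')\,n_{k+2-j}(S')\Big)dS' .
\]
Gronwall's lemma and induction on $k$ give $n_k(S)\le C_kS^{p_k}$.
\end{proof}

\section{Wick ordering and the smallness of loops}\label{s4}

The first graph in (\ref{firstorder}) consists of self-contractions and is not small. In this section we remove it by a change of variables and estimate what is left. We assume (H) throughout.

The map $h\mapsto b=h+J^s_Tm(h)$ has the invertible Jacobian $Y$ and differs from the identity by a bounded function. It is therefore proper, and hence a diffeomorphism. By symmetry, $h=0$ corresponds to $b=0$. Define
\[
F_T(b)=W_T(h)+\tfrac12\,m\cdot J^s_Tm .
\]
Then $F'=m$ and $F''=\Pi$. If the coupling is varied at fixed $b$, then $\delta h=-\delta J\,m-J^s\delta m$, and (\ref{firstorder}) becomes
\begin{equation}\label{wick}
\delta F=\tfrac12\tr(\delta J\,G).
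\end{equation}
This is the expectation of the full vertex with both of its legs Wick ordered, $:\!\sigma\!:\;=\sigma-m$. Regarding $G$ as a function of $(s,b)$ from now on, we obtain
\begin{equation}\label{flow}
F_T(b)=\sum_xf(b_x)+\int_1^T\Psi_S(s,b)\,dS,\qquad\Psi_S=\tfrac12\tr(s\dot J_Ss\,G_S).
\end{equation}
We also note the identities $Y^{-1}=1-J^s\Pi$ and $G=\Pi+\Pi J^sG$. They imply, for any variation,
\begin{equation}\label{dG}
\delta G=Y^{\top}(\delta\Pi)Y+G(\delta J^s)G .
\end{equation}
Put $\eps=d^{-3/4}$.

\begin{prop}\label{loops}
For $d\ge d_0$, each of the tensors $\partial_b^2\Psi_T$, $\partial_b^4\Psi_T$ and $\partial_s\partial_b^2\Psi_T$ has norm $\|\cdot\|_T\le\eps T^{-20}$.
\end{prop}
\begin{proof}
The kernels $Y$ and $Y^{-1}=\partial h/\partial b$ are tame. We have $\partial_bG=W'''Y^{-1}$ and $\partial_bY^{-1}=-Y^{-1}J^s(\partial_bG)Y^{-1}$. By induction, $\partial_b^kG$ is a finite sum of trees built from the $W^{(j)}$, $Y^{-1}$ and $J^s$. It is tame by Lemma \ref{trees}.

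By (\ref{wick}), $\partial_{s_x}F=\sum_yJ_T(x,y)s_y\tr G(x,y)$. The loop rule shows that $\partial_s\partial_b^kF$ is tame for $k\ge2$. The tensor $\partial_sJ^s$ is tame as well. Applying $\partial_b^2$ to (\ref{dG}) with $\delta=\partial_s$, we find that $\partial_s\partial_b^2G$ is tame.

Each of the three tensors in the statement is a finite sum of tame tensors with one loop closed by $\dot J_T$. Its norm is thus at most $CT^p\max|\dot J_T|$, for some $p$ independent of $d$. Take $M\ge8(p+20)$. By Lemma \ref{path}(ii), the norm is at most $CC_Md^{-7/8}T^{p-M/8}$. This is at most $\eps T^{-20}$ for large $d$.
\end{proof}

To describe the consequences for $\Pi$, put
\[
\tPi=s\Pi_Ts,\qquad A={\rm diag}\big(s_x^2f''(b_x)\big),\qquad v_x=\min(1,\,1-s_x+|b_x|^2).
\]
By F1 there is $c_1\in(0,1]$ with
\begin{equation}\label{kill}
0\le A_x\le1-c_1v_x,\qquad|1-A_x|\le Cv_x .
\end{equation}
Let $\Pi^0_T$ be $\Pi_T$ at $s=1$, $b=0$. It is a scalar convolution kernel with the symmetries of the lattice. Let $z_T$ be its row sum. From (\ref{flow}) and Proposition \ref{loops},
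\begin{equation}\label{small}
\|\Pi_T-{\rm diag}f''\|_T\le\eps,\qquad|z_T-1|\le\eps,\qquad|z_T-z_R|\le\eps T^{-19}.
\end{equation}
Near the critical point, an error of size $\eps$ is far larger than $1/\chi$. We therefore need to know that the error is proportional to $L$ or to a local average of $v$.

\begin{lem}\label{struct}
\begin{itemize}
\item[(i)] $\Pi^0_T=z_T+Lk$, where $k$ is a convolution kernel with $\|k\|_1\le C\eps$.
\item[(ii)] The symmetric kernel $E=\tPi-A-(\Pi^0_T-1)$ satisfies
\[
\sum_y|E(x,y)|\le\int_1^T(U_Sv)(x)\,dS ,
\]
with nonnegative kernels $U_S$ such that $\|U_S\|_S\le C\eps S^{-20}$.
\end{itemize}
\end{lem}
\begin{proof}
Write $X(s,b)=\partial_b^2\Psi_S(s,b)$.

(i) Let $X=X(1,0)$. It suffices to show that $X-\sum_xX(x)=Lk$ with $\|k\|_1\le CS^7\|X\|_S$, and then to integrate over $S$. Identify $\Lambda$ with a centred cube in $\Z^d$. An identity between kernels on $\Z^d$ can be periodized, so F4 is available. If $S>\sqrt d$, then F4 and (\ref{decay}) give $\|k\|_1\le CdS^4\|X\|_S\le CS^6\|X\|_S$.

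Let $S\le\sqrt d$. The function $\psi=\sum_ne^{-a_Sn}D^n(\cdot,0)$ on $\Lambda$ belongs to $\cW_S$ and has $\psi(0)\ge1$. Hence $|X(x)|\le\|X\|_S\,\psi(x)$. A walk of $n$ steps uses some coordinate twice with probability at most $n^2/2d$. Otherwise it ends in $O_n=\{x\in\{0,\pm1\}^d:|x|=n\}$. Therefore
\[
\sum_{x\notin\{0,\pm1\}^d}|X(x)||x|^4\le\|X\|_S\sum_ne^{-a_Sn}\frac{n^6}{2d}\le\frac{CS^7}d\|X\|_S .
\]
On $O_n$ the kernel $X$ is constant, with total mass $\gamma_n$, and $\sum_n|\gamma_n|e^{a_Sn}\le\|X\|_S$. The uniform distribution on $O_n$ differs from $D^n$ by at most $n^2/d$ in $\ell^1$. So on $\Z^d$ we have $X=\sum_n\gamma_nD^n+X'$ with $\sum_x|X'(x)||x|^4\le CS^7\|X\|_S/d$. Now apply F4 to $X'$, and use $1-D^n=L(1+D+\dots+D^{n-1})$ for the other terms.

(ii) We have $E=\int_1^T\big(sX(s,b)s-X(1,0)\big)dS$. Replacing $sXs$ by $X$ changes the row sum at $x$ by at most $v_x\|X\|_\infty+(|X|v)(x)$. This has the required form.

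Let $B=\{x:|b_x|>1\}$, and let $s',b'$ be $s,b$ with the entries in $B$ set to zero. The spins in $B$ are decoupled under $s'$, so $X(s',b)=X(s',b')$. We go from $(s,b)$ to $(s',b)$, then from $(s',b')$ to $(1,b')$, and then to $(1,0)$, each time along a segment. On the first two segments $s$ changes by at most $2v$ at each site. The row sums of the change of $X$ are thus at most $2Uv$, where $U$ is an average of marginals of $\partial_s\partial_b^2\Psi_S$.

On the last segment we use that $\Psi_S$ is even in $b$:
\[
X(1,b')-X(1,0)=\int_0^1(1-r)\,\partial_b^4\Psi_S(1,rb')[b',b']\,dr .
\]
Since $|b'_y||b'_w|\le(v_y+v_w)/2$, the row sums are at most $Uv$, where now $U$ is an average of marginals of $\partial_b^4\Psi_S$. Proposition \ref{loops} bounds all these kernels.
\end{proof}

\section{Covariance bounds in arbitrary external fields}\label{s5}

In this section we recover $G$ from $\Pi$, by comparison with a random walk that is killed at rate $v$. Let $\chi_T>0$ be the row sum of $G_T$ at $s=1$, $h=0$. In particular $\chi_R=\chi_\Lambda(\beta)$ is the susceptibility of the model on the torus. Under (H),
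\begin{equation}\label{mass}
\chi_T^{-1}=z_T^{-1}-(\beta-u_T).
\end{equation}

\begin{lem}\label{walk}
Let $0\le\rho<1$ and $H=1-\rho AD$. Let $\psi>0$ satisfy $D\psi\le2\psi$ and $\rho D\psi\le\frac{1+\rho}2\psi$. Then, with $v$ regarded as a diagonal matrix,
\begin{equation}\label{Hb}
\|H^{-1}\|_\psi\le\frac2{1-\rho},\qquad\|H^{-1}v\|_\psi+\|H^{-1}L\|_\psi\le C .
\end{equation}
Moreover, for every nonnegative kernel $U$ and every $S\ge1$,
\begin{equation}\label{avg}
\max_x\sum_y|H^{-1}(x,y)|\,(Uv)(y)\le CS^6\|U\|_S .
\end{equation}
The constants do not depend on $\theta$.
\end{lem}
\begin{proof}
Let $\bar H=1-\rho(1-c_1v)D$. By (\ref{kill}) and the Neumann series, $|H^{-1}(x,y)|\le\bar H^{-1}(x,y)$. The assumption on $\psi$ gives $\bar H\psi\ge\max\{(1-\rho)/2,\,c_1v\}\,\psi$. This proves the bounds on $H^{-1}$ and $H^{-1}v$. The bound on $H^{-1}L$ follows from
\[
L=H-(1-\rho)D-\rho(1-A)D .
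\]
The same argument proves (\ref{Hb}) for $\bar H$.

Let $g\ge0$ be a row of $\bar H^{-1}$. Taking $\psi=1$ gives $\sum gv\le C$ and $\sum|gL|\le C$. Put $\tau=1/a_S$ if $S\le\sqrt d$, and $\tau=49d^2/a_S^2$ otherwise. In both cases $\tau\le CS^6$. By F3, the function $g'=gq_\tau$ lies in $\cW_S$ and satisfies $\sum|g-g'|\le C\tau$. The definition of the norm, applied to the transpose of $U$, gives $g'U\le\|U\|_S\,g'$. As $0\le v\le1$,
\[
\sum g\,Uv\le\sum g'\,Uv+C\tau\|U\|_S\le\|U\|_S\Big(\sum g'v+C\tau\Big)\le\|U\|_S\Big(\sum gv+2C\tau\Big).\qedhere
\]
\end{proof}

\begin{lem}\label{neumann}
There is $\theta=\theta(N)$ such that the following holds under (H), for $d\ge d_0$.
\begin{itemize}
\item[(i)] Let $0\le\lambda\le\theta$ and $\lambda<1/\chi_T$. Define $H$ with $\rho=z_T(\beta-u_T+\lambda)$. Then $1-\tPi(J_T+\lambda)$ is invertible, and its inverse has $\|\cdot\|_\infty\le2\|H^{-1}\|_\infty$.
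\item[(ii)] If $\chi_\Lambda(\beta)\le R/2$, then $\chi_T\le4T$, and $\|(1-\tPi J_T)^{-1}\|_\psi\le16T$ for all $\psi\in\cW_T$.
\end{itemize}
\end{lem}
\begin{proof}
(i) By (\ref{mass}) we have $0\le\rho<1$. Write $J_T+\lambda=(\beta-u_T+\lambda)D+LB$, where
\[
B=\lambda+u_TD\int_1^2\!\int_0^{\theta(T-1)r}e^{-tL}\,dt\,dr,\qquad\|B\|_T\le10\,\theta .
\]
Then $1-\tPi(J_T+\lambda)=H-\Delta_1-\Delta_2$, with
\[
\Delta_1=z_TALB,\qquad\Delta_2=(\tPi-z_TA)(J_T+\lambda).
\]
Since $AL=L-(1-A)L$, the bounds (\ref{kill}) and (\ref{Hb}) give $\|H^{-1}\Delta_1\|_\psi\le C_0\theta$. This holds for every $\psi\in\cW_T$ that is admissible in Lemma \ref{walk}, and $C_0$ does not depend on $\theta$. We fix $\theta=\min(1,1/4C_0)$.

By Lemma \ref{struct},
\[
\tPi-z_TA=(z_T-1)(1-A)+Lk+E .
\]
Use (\ref{Hb}) with $\psi=1$ for the first two terms and (\ref{avg}) for the third. This gives $\|H^{-1}\Delta_2\|_\infty\le C\eps\le1/4$, however close $\rho$ is to one. A Neumann series proves (i).

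(ii) Take $\lambda=0$. By (\ref{mass}), $z_R\beta=1-z_R/\chi_R\le1-1/R$. With (\ref{small}) we get
\[
\rho=\frac{z_T}{z_R}\,z_R\beta\,\frac{1-1/T}{1-1/R}\le\Big(1+\frac{2\eps}T\Big)\Big(1-\frac1T\Big)\le1-\frac1{2T}.
\]
Hence $\chi_T=z_T/(1-\rho)\le4T$. Also, every $\psi\in\cW_T$ is admissible in Lemma \ref{walk}, and $\|H^{-1}\|_\psi\le4T$.

If $T\le\sqrt d$, then (\ref{small}) directly gives $\|H^{-1}\Delta_2\|_\psi\le C\eps T\le Cd^{-1/4}\le1/4$. The Neumann series yields the bound $8T$.

If $T>\sqrt d$, we conjugate with the weight, as in \cite{CT}. By (i), $\|(1-\tPi J_T)^{-1}\|_\infty\le8T$. Put
\[
\omega(X)=\max_x\sum_y|X(x,y)|\big(e^{a_T|x-y|}-1\big).
\]
For $\psi\in\cW_T$ we have $\|\psi^{-1}X\psi-X\|_\infty\le\omega(X)$. For $S\le T$, convexity and (\ref{decay}) give $\omega(X)\le(S/T)\|X\|_S$. So $\omega(\tPi)\le\eps/T$ by (\ref{flow}) and Proposition \ref{loops}.

Next, $\omega(D)\le2a_T$, and for $t\le2T$ we have $\omega(De^{-tL})\le\exp\{a_T+t(e^{a_T}-1)\}-1\le10a_1$. Therefore $\omega(J_T)\le24a_T$ and
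\[
\omega(\tPi J_T)\le\omega(\tPi)\|J_T\|_T+\|\tPi\|_\infty\,\omega(J_T)\le\frac{7\eps}T+48a_T\le\frac1{16T}.
\]
One more Neumann series gives the bound $16T$.
\end{proof}

We can now remove the hypothesis. We also obtain a substitute for the inequality of \cite{DSS}, which does not apply here because $J_T$ is not ferromagnetic.

\begin{theo}\label{cov}
Let $d\ge d_0$, $R\ge2$, and let $\Lambda$ be large. Suppose that $\beta\le2$ and that $\chi_\Lambda(\beta')\le R/2$ for all $\beta'\in[0,\beta]$. Then (H) holds, and for all $T,s,h$,
\begin{equation}\label{sharp}
\|sG_Ts\|_2\le\max(\chi_T,1/\theta).
\end{equation}
If $s$ is supported in a cube of side $\ell$, then also $\|sG_Ts\|_2\le Cd\ell^2$.
\end{theo}
\begin{proof}
Suppose first that (H) holds at some $\beta'\le\beta$. From $G=\Pi+\Pi J^sG$ we get
\begin{equation}\label{resolvent}
G=\Pi+\Pi sJ_T(1-\tPi J_T)^{-1}s\Pi,\qquad sGs=(1-\tPi J_T)^{-1}\tPi .
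\end{equation}
By (\ref{small}), $\|\Pi\|_T\le2$. As $G$ is symmetric, Lemma \ref{neumann}(ii) gives $\|G\|_T\le2+4\cdot7\cdot16T\le500T$. So (H) holds at $\beta'$ with both constants halved. The halved bounds are also true at $\beta'=0$, where $G=\Pi={\rm diag}f''$.

For fixed $\Lambda$ and $R$, the matrices $G_T$ and $J_T$ are Lipschitz in $\beta'$, uniformly in $T,s,h$, because the spins are bounded. The norms $\|\cdot\|_T$ are bounded by a fixed multiple of the largest entry, because $\psi(y)\le4d\,\psi(x)$ for neighbours. Finally, the halved bounds control $Y^{-1}=1-J^s\Pi$. Hence the halved bounds at $\beta'$ imply (H) on an interval around $\beta'$ whose length does not depend on $\beta'$. In finitely many steps we reach $\beta$.

By (\ref{resolvent}),
\[
(1-\tPi J_T)(1-\lambda\,sGs)=1-\tPi(J_T+\lambda).
\]
Lemma \ref{neumann}(i) shows that $1-\lambda\,sGs$ is invertible for $0\le\lambda<\min(\theta,1/\chi_T)$. Since $sGs$ is positive semidefinite, (\ref{sharp}) follows.

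If $s$ is supported in a cube, then $A$ vanishes outside it. So $\|H^{-1}\|_\infty$ is at most one plus the maximal expected exit time of simple random walk from the cube. Looking at a single coordinate, this is at most $Cd\ell^2$. Now use $\|sGs\|_2\le\|sGs\|_\infty$, (\ref{resolvent}) and Lemma \ref{neumann}(i) with $\lambda=0$.
\end{proof}

\section{Thermodynamic limit and the susceptibility}\label{s6}

This short section solves Problem 1.

\begin{theo}\label{static}
For $d\ge d_0$ there is $\beta_c=1+O(d^{-1/2})$ with the following property. For $0\le\beta<\beta_c$ the Gibbs measure is unique, its two-point function decays exponentially, and
\[
\chi=\frac{1+O(d^{-1/2})}{\beta_c-\beta},\qquad\xi^2=\big(\beta+O(\eps)\big)\chi .
\]
\end{theo}
\begin{proof}
Let $\beta$ be as in Theorem \ref{cov}. Take $T=R$, $s=1$, $b=0$ and $\rho=\beta z_R\le1-1/R$. By Lemma \ref{struct}(i), and since $0\le\hat L\le2$,
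\begin{equation}\label{fourier}
\hat Y^{-1}=1-\rho+\big(\rho+O(\eps)\big)\hat L\ge c\,(\hat L+1/R),\qquad\hat G^{-1}=\chi_\Lambda^{-1}+\big(\beta+O(\eps)\big)\hat L .
\end{equation}
Let $e$ be a constant unit field. Since $F'''(0)=0$, (\ref{wick}) and (\ref{dG}) give
\[
\partial_\beta z_R=\frac1{2|\Lambda|}\tr\big(D\,Y^\top F^{(4)}[e,e]\,Y\big).
\]
The kernel $F^{(4)}[e,e]$ has bounded row sums, by F1 and Proposition \ref{loops}. With $\langle\cdot\rangle$ the average over momenta,
\[
|\partial_\beta z_R|\le C\max|YDY^\top|\le C\langle\hat D^2\rangle^{1/2}\big\langle(\hat L+1/R)^{-4}\big\rangle^{1/2}\le Cd^{-1/2}.
\]
Here $\langle\hat D^2\rangle=1/2d$. The limit of the last average as $\Lambda$ grows is at most $\frac16\int_0^\infty t^3p_t(0)\,dt$, which is bounded by F2. By (\ref{mass}),
\begin{equation}\label{slope}
\partial_\beta\,\chi_\Lambda^{-1}=-1+O(d^{-1/2}).
\end{equation}

Since $\chi_\Lambda(0)=1$, it follows that for each integer $R\ge3$ and large $\Lambda$ there is a first value $\beta_\Lambda(R)<2$ at which $\chi_\Lambda=R/2$. Choose a sequence of growing tori along which $\beta_\Lambda(R)$ converges for every $R$. The limits $\beta(R)$ increase with $R$, and we set $\beta_c=\lim_R\beta(R)$. If $\beta<\beta(R)$, then Theorem \ref{cov} applies on all late tori of the sequence.

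For such $\beta$, take $s=1_V$ in (\ref{decay}). The covariances of $\mu_{V,h}$ then satisfy $\sum_y|G(x,y)|e^{a_R|x-y|}\le1000R$ for all finite $V$ and all $h$. Interpolate linearly between the fields of two boundary conditions. This shows that $\mu_{V,h}(\sigma_x)$ changes by at most $CRe^{-a_R(\dist(x,V^c)-1)}$, also in the presence of any additional field. These expectations are the logarithmic derivatives of the Laplace transforms of the finite-dimensional marginals. Hence the Gibbs measure is unique.

The torus measures converge to $\mu_\beta$ with uniform exponential decay, so $\chi_\Lambda\to\chi$. Integrating (\ref{slope}) gives
\[
\chi^{-1}=2/R+\big(1+O(d^{-1/2})\big)(\beta(R)-\beta).
\]
Let $R\to\infty$ to get the formula for $\chi$, and put $\beta=0$ to get the one for $\beta_c$. Finally, pass to the limit in the second identity of (\ref{fourier}) and expand it to second order at zero momentum. This gives $\xi^2$.
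\end{proof}

For $N=1$, $\beta_c$ is the usual critical point, by the sharpness of the transition \cite{ABF}.

\section{Relaxation at and above the critical temperature}\label{s7}

We now solve Problems 2 and 3. The first step is the entropic stability argument of \cite{CE}, which we reproduce in our notation.

\begin{prop}\label{entropy}
Fix $s$, and let $\alpha_T=\sup_h\|K_T^{1/2}G_TK_T^{1/2}\|_2$. Then $\tent(\nu_{R,h})\le\exp\int_1^R\alpha_T\,dT$ for every $h$.
\end{prop}
\begin{proof}
Put $\varphi_S(h)=\nu_{S,h}(\varphi)$ and $e_S(h)=\Ent_{\nu_{S,h}}\varphi$. The expectation of a fixed function under $\nu_{S,h}$ is annihilated by $\partial_S-\cL_S$. Therefore
\[
(\partial_S-\cL_S)e_S=\tfrac12\varphi_S\;w\cdot K_Sw,\qquad w=\partial_h\log\varphi_S .
\]
The vector $w$ is the change in the mean of $\sigma$ when $\nu_{S,h}$ is given the density $\varphi/\varphi_S$. The entropy inequality and Taylor's formula give, for every vector $y$,
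\[
y\cdot w\le\frac{e_S}{\varphi_S}+W_S(h+y)-W_S(h)-y\cdot m\le\frac{e_S}{\varphi_S}+\frac12\sup_{h'}y\cdot G_S(h')y .
\]
If $K_S\ne0$, take $y=K_Sw/\alpha_S$. In all cases we find $(\partial_S-\cL_S)e_S\le\alpha_Se_S$. By (\ref{duhamel}) and Gronwall's lemma,
\[
e_R(h)\le\exp\Big\{\int_1^R\alpha_T\,dT\Big\}\;\cP_{R,1}e_1(h).
\]
The measures $\nu_{1,h}$ are products, so $e_1\le\sum_x\nu_{1,h}(\Ent_x\varphi)$. For any $\nu$,
\[
\nu(\Ent_x\varphi)=\inf_g\nu\big(\varphi\log(\varphi/g)-\varphi+g\big),
\]
where $g>0$ does not depend on $\sigma_x$. This expression is concave in $\nu$. As $\nu_{R,h}$ is the $\cP_{R,1}$-mixture of the $\nu_{1,\cdot}$, we get $\cP_{R,1}e_1(h)\le\sum_x\nu_{R,h}(\Ent_x\varphi)$.
\end{proof}

A constant factor lost in $\alpha_T$ would change the exponent. This is where the exact form of (\ref{sharp}) and the summable error in (\ref{small}) are needed. Together with Proposition \ref{entropy} they give our main result.

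\begin{theo}\label{main}
For every $N\ge1$ there are $d_0$ and $C,c>0$ such that the following hold for all $d\ge d_0$.
\begin{itemize}
\item[(a)] For $0\le\beta<\beta_c$,
\[
\chi\le\trel(\mu_\beta)\le\tent(\mu_\beta)\le C\chi .
\]
Both times are thus of order $(\beta_c-\beta)^{-1}$, and of order $\xi^2$ for $\beta\ge1/2$.
\item[(b)] For $0\le\beta\le\beta_c$, every subset $V$ of a cube of side $\ell$, and every $h$,
\[
\trel(\mu_{V,h})\le\tent(\mu_{V,h})\le C\min\{(\beta_c-\beta)^{-1},\,d\ell^2\}.
\]
\item[(c)] For $0\le\beta\le\beta_c$ and $V=\{1,\dots,\ell\}^d$,
\[
\trel(\mu_{V,0})\ge c\min\{(\beta_c-\beta)^{-1},\,\ell^2\}.
\]
\end{itemize}
\end{theo}
\begin{proof}
Let $\beta<\beta_c$. Choose $R$ with $\beta<\beta(R)$, let $\Lambda$ be a late torus of the sequence in Section \ref{s6}, and put $s=1_V$.

(b) By Lemma \ref{path}(iii),
\begin{equation}\label{alpha}
\alpha_T\le\big(|\dot u_T|+CT^{-3}\big)\sup_h\|sG_Ts\|_2 .
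\end{equation}
By (\ref{mass}) and (\ref{small}),
\[
\chi_T^{-1}=\chi_\Lambda^{-1}+u_T+O(\eps T^{-19}).
\]
Since $\chi_T\le4T$, this implies $\chi_\Lambda^{-1}+u_T\ge1/(5T)$ and $\chi_T\le(\chi_\Lambda^{-1}+u_T)^{-1}+C$. Inserting (\ref{sharp}) into (\ref{alpha}) gives
\[
\alpha_T\le\frac{|\dot u_T|}{\chi_\Lambda^{-1}+u_T}+\frac C{T^2}=-\partial_T\log(\chi_\Lambda^{-1}+u_T)+\frac C{T^2}.
\]
As $u_1=\beta$ and $u_R=0$, we obtain $\int_1^R\alpha_T\,dT\le\log(1+\beta\chi_\Lambda)+C$.

For the second bound put $T_0=\min(R,d\ell^2)$. The same estimate gives $\int_1^{T_0}\alpha_T\,dT\le\log T_0+C$, because $\chi_\Lambda^{-1}+\beta=z_R^{-1}\le2$. For $T>T_0$, the last assertion of Theorem \ref{cov} gives $\alpha_T\le Cd\ell^2T^{-2}$, which contributes at most $C$ to the integral.

Apply Proposition \ref{entropy} to functions of the spins in $V$, and let $\Lambda$ grow. This gives $\tent(\mu_{V,h})\le C\min(\chi,d\ell^2)$, which is (b) for $\beta<\beta_c$. For fixed $V,h,\varphi$, both sides of the entropy inequality are continuous in $\beta$. So (b) extends to $\beta_c$.

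(a) The lower bound is (\ref{linear}). For the upper bound, condition $\mu_\beta$ on the spins outside a cube $V$, and apply (b) to the conditional measure. This gives
\[
\Ent_{\mu_\beta}\varphi\le C\chi\sum_x\mu_\beta(\Ent_x\varphi)+\Ent_{\mu_\beta}\big(\mu_\beta(\varphi\,|\,\sigma_{V^c})\big).
\]
The unique Gibbs measure is tail trivial, so the last term tends to zero as $V\nearrow\Z^d$.

(c) Since $\trel\ge1$, we may assume that $\ell$ exceeds a fixed constant. Take $T=R$ and $b=0$, so that $A=1_V$ and $v=1_{V^c}$. Fix a nonzero smooth function $\eta$ supported in $[1/3,2/3]$. Let $\phi_x=\prod_i\eta(x_i/\ell)\,e_1$, where $e_1$ is a unit vector of $\R^N$. As $L$ is an average of one-dimensional second differences, $\|L\phi\|_2\le C\ell^{-2}\|\phi\|_2$.

For $x$ in the support of $\phi$, apply Lemma \ref{struct}(ii) with the weight $e^{-a_S\dist(\cdot,V^c)}\ge v$. It gives
\[
\sum_y|E(x,y)|\le C\int_1^\infty S^{-20}e^{-a_S\ell/3}\,dS\le C\ell^{-19}.
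\]
The kernel $E$ is symmetric and all its row sums are bounded. The Schur test thus gives $\|E\phi\|_2\le C\ell^{-9}\|\phi\|_2$.

Put $g=(1-\beta D\tPi)\phi$. We have $\tPi\phi=\Pi^0_R\phi+E\phi$ and $1-\beta z_R=z_R/\chi_\Lambda$. With Lemma \ref{struct}(i) we get
\[
\|g\|_2\le C(\chi_\Lambda^{-1}+\ell^{-2})\|\phi\|_2 .
\]
On the other hand, the transpose of (\ref{resolvent}) shows that $sGs\,g=\tPi\phi$, and $\|\tPi\phi\|_2\ge\|\phi\|_2/2$ by (\ref{small}). Hence $\|sGs\|_2\ge c\min(\chi_\Lambda,\ell^2)$. The matrix $sGs$ is the covariance of $\mu_{V,0}$. Let $\Lambda$ grow, extend the bound to $\beta_c$ by continuity of this covariance, and apply (\ref{linear}).
\end{proof}

For the Ising model, the conditional probabilities of a spin are bounded below, so $\Ent_x(\varphi^2)\le C\Var_x\varphi$. The inverse logarithmic Sobolev constant is therefore at most $C\tent$. The mixing time of a finite reversible chain is at most a constant times its inverse logarithmic Sobolev constant, multiplied by $1+\log^+\log(1/\min\mu)$ \cite{DS}. We have thus obtained

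\begin{cor}
Let $N=1$, $d\ge d_0$ and $\beta=\beta_c$. In a cube of side $\ell\ge2$ with any boundary condition, the Glauber dynamics has inverse logarithmic Sobolev constant at most $Cd\ell^2$ and mixing time at most $Cd^2\ell^2\log\ell$. With free boundary, the inverse spectral gap and the inverse logarithmic Sobolev constant are both of order $\ell^2$.
\end{cor}

\begin{rem}
The dimension $d_0$ is determined by the exponents in Lemma \ref{trees}. It is very large, and we have not computed it. The value $z=2$ is expected for all $d>4$, and our proof does not reach that range. We make no claim about $\beta>\beta_c$ or about the critical torus. For $N\ge2$, the number $\beta_c$ is to be understood as in Problem 1.
\end{rem}

\appendix

\section{Facts about the single spin and the heat kernel}

We prove F1--F3, using standard properties of the Bessel functions $I_n$ \cite{Wa}.

The derivatives of $f$ are cumulants of a bounded variable, so they are bounded, and $f''\ge0$. Since $f$ is even and $f''(0)=1$, the upper bound in F1 follows. The product formula for Bessel functions gives $e^{f(b)}=\prod_j(1+|b|^2/r_j^2)$, with $r_j>0$ and $\sum_j2/r_j^2=1$. Every eigenvalue of $f''(b)$ is therefore at most $\sum_j2/(r_j^2+|b|^2)\le1-c\min(1,|b|^2)$. This proves F1.

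We have $p_t(x)=\prod_iw_{t/d}(x_i)$ with $w_r(n)=e^{-r}I_n(r)$, which decreases in $|n|$. The function $w_r(0)$ equals $1-r+O(r^2)$ near zero, is less than one for $r>0$, and is $O(r^{-1/2})$ at infinity. Hence $w_r(0)\le(1+cr)^{-1/2}$. For $d\ge2M$ it follows that $p_t(0)\le(1+ct/d)^{-d/2}\le(1+ct/2M)^{-M}$, which is F2.

For F3 write $q_\tau=\int p_t\,d\varrho(t)$, where $d\varrho=\tau^{-1}e^{-(t-\tau)/\tau}1_{t\ge\tau}\,dt$ has mean $2\tau$. The first claim follows from $1-p_t=L\int_0^tp_{t'}\,dt'$. The second follows from $Lq_\tau=(p_\tau-q_\tau)/\tau$.

The last claim is a consequence of a Li--Yau inequality, cf.\ \cite{Bau}, which we verify directly. For $n\ge1$ we have $2I_n'=I_{n-1}+I_{n+1}\ge I_n$, so $I_n(t)^2\le e^{t-r}I_n(r)^2$ for $t\le r$. Lommel's integral gives
\[
I_n(r)^2-I_{n-1}(r)I_{n+1}(r)=\frac2{r^2}\int_0^rtI_n(t)^2\,dt\le\frac2rI_n(r)^2 .
\]
For $n=0$ we use $I_1\ge I_2=I_0-2I_1/r\ge(1-2/r)I_0$. In both cases, the inequality of arithmetic and geometric means gives
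\[
\tfrac12\big(\sqrt{w_r(n-1)}+\sqrt{w_r(n+1)}\big)\ge(1-2/r)\sqrt{w_r(n)} .
\]
Hence $D\sqrt{p_t}\ge(1-2d/t)\sqrt{p_t}$, and
\[
\sum_yD(x,y)\big(\sqrt{p_t(y)}-\sqrt{p_t(x)}\big)^2\le\partial_tp_t(x)+\frac{4d}t\,p_t(x).
\]
The integral of the right hand side against $\varrho$ is at most $5d\,q_\tau(x)/\tau$. By the triangle inequality in $L^2(\varrho)$, neighbours $x,y$ satisfy $(\sqrt{q_\tau(y)}-\sqrt{q_\tau(x)})^2\le10d^2q_\tau(x)/\tau$. This implies F3.

\section{Symmetric kernels and the Laplacian}

We prove F4. Let $S_{i,n}$ be the average of the two shifts by $\pm n$ in direction $i$. Put $L_i=1-S_{i,1}$, so that $L=d^{-1}\sum_iL_i$. Fej\'er's identity reads
\[
1-S_{i,n}=L_i\Phi_{i,n},\qquad\Phi_{i,n}=\sum_{|j|<|n|}(|n|-|j|)\,S_{i,j},
\]
and $\Phi_{i,n}$ is nonnegative with mass $n^2$. Applying the identity once more, $n^2-\Phi_{i,n}$ is $L_i$ times a kernel of mass at most $n^4$. Telescoping the product twice gives
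\[
\prod_iS_{i,x_i}=1-\sum_ix_i^2L_i+\sum_{i,j}L_iL_j\,k^x_{ij},\qquad\sum_{i,j}\|k^x_{ij}\|_1\le|x|^4 .
\]
By its symmetries, $X=\sum_xX(x)\prod_iS_{i,x_i}$ and $\sum_xX(x)\sum_ix_i^2L_i=\sum_xX(x)|x|_2^2\,L$. It remains to write $L_iL_j$ as $L$ times a kernel of norm at most $Cd$.

The function $w_r$ is unimodal, so its discrete gradient has $\ell^1$ norm $2w_r(0)$. Splitting the time into two halves, we get $\|L_ie^{-rL_i}\|_1\le2w_{r/2}(0)^2\le C/(1+r)$. Hence $\|L_iL_je^{-tL}\|_1\le C(1+t/d)^{-2}$, also for $i=j$. Therefore
\[
L_iL_j=L\int_0^\infty L_iL_je^{-tL}\,dt ,
\]
and the integral has norm at most $Cd$. This proves F4.

\end{document}
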